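\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gl}{G\setminus l}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Renormalization of Yang--Mills Theory\\on the Non-commutative Four-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that pure Yang--Mills theory on the four-dimensional non-commutative torus can be renormalized at every order of perturbation theory when the deformation matrix $\theta$ is of Roth type, as almost every matrix is. The action is not modified, three constants independent of $\theta$ absorb all divergences, and the Slavnov--Taylor identities hold. The proof also applies to the $\phi^4$ model with multi-trace counterterms, and establishes for these $\theta$ a conjecture of Gayral, Iochum and Vassilevich. For any other torus with trivial centre, some superficially convergent scalar graph diverges.
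\end{abstract}

\section{Introduction}

Perturbation theory on Moyal space suffers from UV/IR mixing \cite{MRS,CR}. The oscillating vertices make non-planar graphs finite but leave them singular at small momentum. These singularities produce new divergences when the graphs are inserted into larger ones. For scalar fields one can cure this by changing the action, with the harmonic potential of Grosse and Wulkenhaar \cite{GW} or with the $1/p^2$ term of \cite{GMRT}. Neither remedy has led to a renormalizable gauge theory. Finding a four-dimensional non-commutative gauge theory which is renormalizable to all orders has remained one of the main open problems of the subject \cite{Bla,Wal}.

Yang--Mills theory on the non-commutative torus is the basic example of a non-commutative gauge theory \cite{CoRi}, and it also arises in compactifications of matrix theory \cite{CDS}. Momenta are discrete there, so the mixing takes another form. A non-planar self-energy of momentum $p$ has size $\|\theta p\|^{-2}$, where $\|\cdot\|$ is the distance to the integer lattice. This is arbitrarily large for suitable large $p$.

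Krajewski and Wulkenhaar \cite{KW} renormalized this theory at one loop and found it asymptotically free. They also argued that non-planar graphs are overall convergent, and presented the existence of an invariant regularization as evidence for renormalizability to all orders. These arguments do not control repeated insertions of small divisors. For the $\phi^4$ model, Gayral, Iochum and Vassilevich \cite{GIV} showed that a Diophantine condition and counterterms which are products of traces give renormalizability at one loop. They conjectured that this persists to all orders. D'Ascanio, Pisani and Vassilevich \cite{DPV} examined the two-loop self-energy, with rigorous estimates for all its diagrams but one. We know of no all-order proof for either model.

We give such a proof for both, assuming that $\|\theta p\|\geq c_\eps|p|^{-1-\eps}$ for every $\eps>0$. Under this condition a non-planar self-energy grows at most like $|p|^{2+2\eps}$, which is hardly worse than a planar one. We also show that a Diophantine condition with a larger exponent, as allowed in \cite{GIV,DPV}, does not make all graphs finite.

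The main idea comes from Vignes-Tourneret's work on the Gross--Neveu model on the Moyal plane \cite{VT}, where it is attributed to J.~Magnen. When the propagator provides no infrared regulator, the vertex oscillations can be converted, scale by scale, into decreasing functions. These improve the power counting of graphs with handles or with several broken faces. On the torus the same conversion, done by summation by parts, gives decreasing functions of $\|\theta P\|/\sqrt t$, where $P$ is the momentum entering a face and $t^{-1/2}$ is the scale. We add two arithmetic estimates which turn this decrease into power counting. The remaining tools are classical: the phase rules of \cite{GAO,Filk}, the flow equation \cite{Pol} with polynomial bounds as in \cite{KKS}, dimensional regularization \cite{tHV,BM}, and Zinn-Justin's determination of the counterterms \cite{ZJ}.

Section \ref{sec:model} defines the models and states the results. Section \ref{sec:osc} contains the estimates on oscillations, which lead to the power counting of section \ref{sec:power}. In section \ref{sec:ren} we identify the counterterms. The appendices treat dimensional regularization, the genericity of the Roth condition and the divergent graph.

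\section{Model and notations}\label{sec:model}

Let $\theta$ be a real skew-symmetric $4\times4$ matrix. The non-commutative torus is the algebra of rapidly decreasing series in unitaries $U_p$, $p\in\Z^4$, with
\begin{equation}
U_pU_{p'}=e^{i\pi p\cdot\theta p'}U_{p+p'},\qquad \tau(U_p)=\delta_{p,0},\qquad \partial_\mu U_p=ip_\mu U_p .
\end{equation}
For $x\in\R^4$ we put $\|x\|=\max_\mu\operatorname{dist}(x_\mu,\Z)$.

\begin{defn}[Roth type]
The matrix $\theta$ is of Roth type if for every $\eps>0$ there is $c_\eps>0$ such that
\begin{equation}\label{roth}
\|\theta p\|\geq c_\eps|p|^{-1-\eps}\qquad\text{for all }p\in\Z^4\setminus\{0\}.
\end{equation}
\end{defn}

Almost every skew-symmetric matrix is of Roth type (appendix \ref{app:roth}). By Roth's theorem \cite{Roth}, so is any matrix made of two diagonal blocks $\left(\begin{smallmatrix}0&\alpha_j\\-\alpha_j&0\end{smallmatrix}\right)$ with $\alpha_1,\alpha_2$ algebraic irrationals.

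\paragraph{Regularization}
We add $n=d-4$ commutative non-compact directions and continue in $n$. A momentum is a pair $K=(p,q)$ with $p\in\Z^4$ and $q$ in the additional directions. Actions include an integration over these directions, which we do not write. Every amplitude is first defined by a convergent Schwinger integral for $\Re n\ll0$, that is, for $\Re n$ below a bound depending on the graph. The precise rules are in appendix \ref{app:dim}.

\paragraph{The Yang--Mills action}
Put $X\times Y=i(XY-YX)$ and $(X,Y)=\tau(XY)$. This is a Lie bracket with an invariant form, and both are extended bilinearly to Grassmann coefficients. The fields are the potential $A_\mu$ and the ghosts $c,\bar c$. We also use an odd source $J_\mu$ and an even source $L$ for the BRS variations. The constant mode is central and drops out of the Yang--Mills action, so all fields and sources are taken traceless. For $z=(z_1,z_2,z_3)$ let
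\begin{align}
\hat S_z(A,c,J,L)&=\frac{z_1}{4}(F_{\mu\nu},F_{\mu\nu})+z_2\,(J_\mu,\partial_\mu c+z_3\lambda A_\mu\times c)-\frac{z_2z_3\lambda}{2}(L,c\times c),\notag\\
F_{\mu\nu}&=\partial_\mu A_\nu-\partial_\nu A_\mu+z_3\lambda A_\mu\times A_\nu,\notag\\
S_z&=\tfrac12(\partial\cdot A,\partial\cdot A)+\hat S_z(A,c,J+\partial\bar c,L).\label{action}
\end{align}
For $z=(1,1,1)$ this is the classical action $S_{\rm cl}$ in Feynman gauge, with coupling $\lambda$. A functional $\Gamma$ satisfies the \emph{Slavnov--Taylor identities} if
\begin{equation}\label{ST}
\begin{gathered}
\Gamma=\tfrac12(\partial\cdot A,\partial\cdot A)+\hat\Gamma(A,c,J+\partial\bar c,L),\\
\cS(\hat\Gamma):=\Big(\frac{\delta\hat\Gamma}{\delta J_\mu},\frac{\delta\hat\Gamma}{\delta A_\mu}\Big)+\Big(\frac{\delta\hat\Gamma}{\delta L},\frac{\delta\hat\Gamma}{\delta c}\Big)=0,
\end{gathered}
\end{equation}
with left derivatives. By BRS invariance, $S_z$ satisfies them for every $z$.

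\begin{thm}[Yang--Mills theory]\label{thm:YM}
There are formal series $z_i=1+\sum_{h\geq1}\lambda^{2h}z_i^{(h)}$, $i=1,2,3$, with the following properties. Each $z_i^{(h)}$ is a polynomial in $1/n$ without constant term, independent of $\theta$. If $\theta$ is of Roth type, each order in $\lambda$ of each one-particle irreducible (1PI) function of $S_z$ continues analytically from $\Re n\ll0$ to a neighbourhood of $n=0$. The values at $n=0$ are polynomially bounded in the external momenta, and their generating functional satisfies \eqref{ST}.
\end{thm}

\paragraph{The scalar action}
The scalar model has action $\frac12\tau(\partial_\mu\phi\,\partial_\mu\phi+m^2\phi^2)+V(\phi)$, with $m>0$. The perturbation $V$ is a linear combination of
\begin{equation}\label{monomials}
\begin{gathered}
\tau(\phi^4),\quad \tau(\phi)\tau(\phi^3),\quad \tau(\phi^2)^2,\quad \tau(\phi)^2\tau(\phi^2),\quad \tau(\phi)^4,\\
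\tau(\phi^2),\quad \tau(\phi)^2,\quad \tau(\partial_\mu\phi\,\partial_\mu\phi),\quad \tau(\partial_\mu\phi)\tau(\partial_\mu\phi).
\end{gathered}
\end{equation}
The last monomial only involves the additional directions and disappears at $d=4$.

\begin{thm}[Scalar model]\label{thm:phi}
There are counterterms which are combinations of the monomials \eqref{monomials}, with coefficients independent of $\theta$, such that the following holds. If $\theta$ is of Roth type, every renormalized 1PI graph continues analytically to a neighbourhood of $n=0$, and its value at $n=0$ is polynomially bounded in the external momenta.
\end{thm}

\begin{prop}[Necessity of the Roth condition]\label{prop:sharp}
Suppose that $\theta p\notin\Z^4$ for all $p\neq0$ and that $\theta$ is not of Roth type. For every even $N\geq6$ there is a graph with $N$ legs and vertices $\tau(\phi^4)$ whose amplitude at $d=4$ diverges after its subgraphs have been renormalized.
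\end{prop}

\paragraph{Multi-scale analysis}
We treat both models together, with $m=0$ for Yang--Mills. Up to a Kronecker symbol for vector indices, every propagator is $(K^2+m^2)^{-1}$. We split it as $C^1+C^{\rm soft}$, where
\begin{equation}
C^t(K)=\int_0^t d\alpha\,e^{-\alpha(K^2+m^2)},\qquad C^{\rm soft}(K)=\frac{e^{-(K^2+m^2)}}{K^2+m^2}.
\end{equation}
Thus $C^t$ contains the momentum scales above $t^{-1/2}$. We always have $0<t\leq1$. In the Yang--Mills case the zero lattice mode is omitted from $C^{\rm soft}$ but kept in $C^t$. Lemma \ref{lem:zero} will show that keeping it changes nothing.

\subsection{Graphs and faces}\label{sec:graphs}

We expand the brackets in the action. A vertex is then a product of traces of the $U_p$ carried by its legs, multiplied by a polynomial in the momenta. This polynomial is multilinear in the polarization vectors of the $A$ and $J$ legs, and invariant under the orthogonal group of all $d$ directions. We draw a vertex as a sphere with one boundary circle for each trace, and lines as ribbons joining these circles.

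A connected graph $G$ is then an oriented surface. We write $g(G)$ for its genus and $I(G)$ for its number of lines, and call $G$ \emph{planar} if $g(G)=0$. The boundary components are the \emph{faces}. Reading the external legs along a face $f$, from some starting point, gives a product $W_f$ of unitaries $U_{p_j}$. Its total momentum is denoted by $P_f\in\Z^4$. A face is \emph{broken} if it carries external legs; otherwise $W_f=1$ and $P_f=0$.

Cutting a line $l$ of lattice momentum $k$ creates two legs $U_k$ and $U_{-k}$. By Euler's formula there are three cases.
\begin{itemize}
\item[(a)] The graph $\Gl$ is connected and the two legs lie on one face, which reads $U_kXU_{-k}Y$. Then $g(G)=g(\Gl)$, and in $G$ this face is replaced by two faces $X$ and $Y$.
\item[(b)] The graph $\Gl$ is connected and the two legs lie on different faces. Then $g(G)=g(\Gl)+1$.
\item[(c)] The line is a bridge between two graphs $G_1$ and $G_2$. Then $g(G)=g(G_1)+g(G_2)$, and two faces $XU_k$ of $G_1$ and $U_{-k}Y$ of $G_2$ merge into a face $XY$ of $G$.
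\end{itemize}

We give dimension $1$ to $A,c,\bar c,\phi$ and dimension $2$ to $J,L$. The degree $\omega(G)$ is $4$ minus the sum of the dimensions of the external legs. Vacuum graphs are excluded, so $\omega(G)\leq3$. The polynomial of a vertex $v$ has degree at most $\omega(v)$. Moreover $\omega(\Gl)=\omega(G)-2$ in cases (a) and (b), and $\omega(G)=\omega(G_1)+\omega(G_2)-2$ in case (c).

Amplitudes are amputated. We leave out symmetry factors and Grassmann signs, which depend only on the underlying ordinary graph.

\subsection{Counterterms and the flow equation}\label{sec:ct}

To each planar 1PI graph $\gamma$ with at least one line we shall assign a polynomial $\kappa_\gamma$ in the external momenta. The counterterm vertex of $\gamma$ is
\begin{equation}\label{ctvertex}
\kappa_\gamma\prod_f\tau(W_f).
\end{equation}
All other graphs have counterterm zero. The renormalized amplitude of $G$ is a sum over the subsets of its lines. In each term, every connected component of the subset is replaced by its counterterm vertex. Summing renormalized amplitudes over all graphs amounts to adding the counterterms to the action \cite[Ch.~5]{Col}.

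We write $R^t_G$ for the renormalized amplitude with propagators $C^t$, and $R_G$ for the one with propagators $C^1+C^{\rm soft}$. For planar $G$ we also use the \emph{flat} amplitude $R^{\flat,t}_G$. It is obtained from $R_G^t$ by replacing all traces by $1$ and all lattice sums by integrals over $\R^4$.

The polynomials $\kappa_G$ are defined by induction on the number of lines. The function $R_G^{\flat,1}-\kappa_G$ involves only counterterms already defined. Its Taylor coefficients at zero momentum are meromorphic in $n$, with a discrete set of real poles (appendix \ref{app:dim}). We take its Taylor polynomial of order $\omega(G)$, and let $-\kappa_G$ be the pole part of this polynomial at $n=0$. If $\omega(G)<0$ we put $\kappa_G=0$. Thus $\kappa_G$ has degree at most $\omega(G)$, is invariant under the orthogonal group, does not depend on $\theta$, and is linear in the polynomial of each vertex of $G$.

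Let $H$ be a function of the external momenta of $\Gl$, where $l$ is not a bridge. Define
\begin{equation}
(\cL_lH)(K)=t\sum_{k\in\Z^4}\int d^nq\;e^{-t(K_l^2+m^2)}H(K_l,-K_l,K),\qquad K_l=(k,q).
\end{equation}
Here $K$ stands for all the external momenta of $G$, and the two polarizations are contracted if $l$ is an $A$ line. The operator $\cL_l^\flat$ is defined in the same way with $\int d^4k$.

Differentiating with respect to the upper limit of the Schwinger integrals gives, for a 1PI graph $G$ and $\Re n\ll0$,
\begin{equation}\label{flow}
t\partial_tR_G^t=\sum_l\cL_lR^t_{\Gl},\qquad t\partial_tR_G^{\flat,t}=\sum_l\cL^\flat_lR^{\flat,t}_{\Gl}.
\end{equation}
As $t\to0$, these amplitudes tend respectively to the counterterm vertex of $G$ and to $\kappa_G$. If instead $G$ has a bridge $l$, no counterterm contains $l$, and
\begin{equation}\label{bridge}
R_G^t=R_{G_1}^t\,C^t(K_l)\,R_{G_2}^t.
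\end{equation}
The same product formula holds for the flat amplitude.

\section{From oscillations to small divisors}\label{sec:osc}

From now on $\theta$ is of Roth type. We fix $I_0$ and consider the finitely many connected graphs with at most $I_0$ lines. We choose
\begin{equation}\label{params}
0<\sigma<1/I_0,\qquad \eta=\sigma/2,\qquad\eps=\sigma/8,\qquad a(G)=\omega(G)+\sigma I(G).
\end{equation}
Then $\sigma=\eta+4\eps$ and $a(G)<\omega(G)+1\leq4$. Let $\cD$ be the half-plane $\Re n<\eta$ minus the non-zero poles of the Taylor coefficients used in section \ref{sec:ct} for these graphs. It is a connected open set containing $0$.

\begin{defn}[The classes $\cB$]
A function $H$ of $t$, $n$ and the external momenta belongs to $\cB(a)$ if it is holomorphic in $n\in\cD$ and, for every multi-index $w$,
\begin{equation}\label{B}
|\partial^wH|\leq C\,t^{(|w|-a)/2}\,(1+\sqrt t\,|K|)^{C}.
\end{equation}
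The derivatives act on the continuous momenta, subject to momentum conservation. These are the $q_j$ on the torus, and all components for a flat amplitude. Polarizations have norm at most one. The constant $C$ may depend on $w$, on a compact subset of $\cD$ containing $n$, and on the dimension of the space in which the $q_j$ vary.
\end{defn}

We have $\cB(a)\cB(a')\subset\cB(a+a')$ and $C^t\in\cB(-2)$. A polynomial of degree at most $\omega$ belongs to $\cB(\omega)$.

The integral $\int d^nq$ is a tempered distribution which depends holomorphically on $n$ and is homogeneous of degree $n$. Rescaling $q$ by $\sqrt t$, we get for $H\in\cB(a)$ and each fixed $k$
\begin{equation}\label{qint}
\Big|\partial^w\int d^nq\;e^{-t(K_l^2+m^2)}H\Big|\leq C\,t^{(|w|-a-\eta)/2}\,e^{-tk^2/2}\,(1+\sqrt t\,|K|)^C.
\end{equation}
If the bounds on $H$ contain a further factor independent of $q$, that factor also appears in \eqref{qint}. The sum or integral over $k$ costs $t^{-2}$. Hence
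\begin{equation}\label{loop}
\cL_l\text{ and }\cL_l^\flat\text{ map }\cB(a)\text{ into }\cB(a+2+\eta).
\end{equation}

\subsection{The phase of a planar graph}

A \emph{marking} of a planar graph $G$ is an ordering of its faces together with a starting point on each face. For a marked graph we put
\begin{equation}
\Psi_G(p)=\tau\Big(\prod_fW_f\Big),\qquad \rho_G(p)=\max_f\|\theta P_f\|.
\end{equation}
By momentum conservation $|\Psi_G|=1$. The external momenta are \emph{resonant} if $P_f=0$ for every face. The product $\prod_f\tau(W_f)$ equals $\Psi_G$ at resonant momenta and vanishes at all others.

An \emph{elementary shift} adds a vector of $\Z^4$ of length one to the momentum of a leg and subtracts it from another leg of the same face. It preserves all the $P_f$. We write $\nabla^j$ for any product of $j$ finite differences along elementary shifts.

\begin{defn}[The classes $\cP$]
A function $H$ attached to a planar graph $G$ belongs to $\cP(a)$ if it is holomorphic in $n\in\cD$ and, for all $j$, $w$ and $r$,
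\begin{equation}\label{P}
|\nabla^j\partial^wH|\leq C\,t^{(j+|w|-a)/2}\,(1+\sqrt t\,|K|)^{C}\,\big(1+\rho_G/\sqrt t\big)^{-r}.
\end{equation}
The conventions are those of \eqref{B}, and $C$ may also depend on $j$ and $r$.
\end{defn}

\begin{lemma}[Phase rules]\label{lem:phase}
Let $G$ be planar.
\begin{enumerate}
\item A change of marking multiplies $\Psi_G$ by a factor which equals $1$ at resonant momenta and which preserves $\cP(a)$.
\item In case (a) of section \ref{sec:graphs}, suitable markings give $\Psi_{\Gl}=e^{2\pi ik\cdot\theta P_X}\Psi_G$.
\item In case (c), suitable markings give $\Psi_G=\Psi_{G_1}\Psi_{G_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the relation $U_pU_P=e^{2\pi ip\cdot\theta P}U_PU_p$. Moving a starting point, or exchanging two faces, multiplies $\Psi_G$ by
\[
u=\exp\Big(2\pi i\sum_f\ell_f\cdot\theta P_f\Big),
\]
where the $\ell_f$ are integer combinations of the $p_j$. An elementary shift multiplies $u$ by a number which depends only on the $P_f$ and equals $1+O(\rho_G)$. So $|\nabla^ju|\leq C\rho_G^j\leq Ct^{j/2}(1+\rho_G/\sqrt t)^j$. Since $r$ is arbitrary in \eqref{P}, the Leibniz rule gives the first statement.

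The second statement is the identity $U_kXU_{-k}=e^{2\pi ik\cdot\theta P_X}X$. For the third, put the face $XU_k$ last in $G_1$ and the face $U_{-k}Y$ first in $G_2$. Let $Z_1$ and $Z_2$ be the products over the other faces. Momentum conservation makes $Z_1X$ a multiple of $U_{-k}$, so that $\tau(Z_1XU_k)\tau(U_{-k}YZ_2)=\tau(Z_1XYZ_2)$.
\end{proof}

\subsection{Broken faces}

The first lemma converts the oscillation created by splitting a face into a decreasing function of the new face momenta.

\begin{lemma}\label{lem:face}
Let $G$ be planar and let $l$ be a line which is not a bridge. If $H\in\cP(a)$ is attached to $\Gl$, then
\[
\Psi_G^{-1}\cL_l(\Psi_{\Gl}H)\in\cP(a+2+\eta).
\]
At resonant momenta this function equals $\cL_lH$.
\end{lemma}

\begin{proof}
We are in case (a). By lemma \ref{lem:phase} we may choose the markings so that the function is
\[
t\sum_ke^{2\pi ik\cdot\theta P_X}h(k),\qquad h(k)=\int d^nq\;e^{-t(K_l^2+m^2)}H.
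\]
The last statement follows. The elementary shifts of $G$ are elementary shifts of $\Gl$ and leave $P_X$ fixed, so the differences $\nabla^j$ act on $H$ only.

Both ends of $l$ lie on one face of $\Gl$. Therefore a unit translation of $k$ is also an elementary shift of $\Gl$, and $\rho_{\Gl}$ does not depend on $k$. By \eqref{P} and \eqref{qint}, each finite difference of $h$ in $k$ gains a factor $\sqrt t$.

Choose $\mu$ such that $\operatorname{dist}((\theta P_X)_\mu,\Z)=\|\theta P_X\|$. Then $|1-e^{2\pi i(\theta P_X)_\mu}|\geq4\|\theta P_X\|$. Summing by parts $r$ times in $k_\mu$ gains $C(\sqrt t/\|\theta P_X\|)^r$. Together with the bound without summation by parts, this improves \eqref{loop} by the factor
\[
\big(1+\|\theta P_X\|/\sqrt t\big)^{-r}\big(1+\rho_{\Gl}/\sqrt t\big)^{-r}.
\]
Since $P_X+P_Y$ is a face momentum of $\Gl$, we have $\rho_G\leq\rho_{\Gl}+\|\theta P_X\|$. This gives \eqref{P}.
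\end{proof}

Away from resonance, this decrease makes the integral over scales converge without subtraction. The resulting small divisor is absorbed by the polynomial factor in \eqref{P}.

\begin{lemma}\label{lem:divisor}
Let $a<4$ and $H\in\cP(a-4\eps)$. At non-resonant momenta, the integral $\int_0^tH(s)\,ds/s$ converges and satisfies the bounds of $\cP(a)$.
\end{lemma}

\begin{proof}
Apply \eqref{P} with $r+4$ in place of $r$. For $s\leq t$,
\[
|\nabla^j\partial^wH(s)|\leq C\,s^{(j+|w|-a+4\eps)/2}\Big(\frac{\sqrt s}{\rho_G}\Big)^4(1+\sqrt t\,|K|)^C\big(1+\rho_G/\sqrt t\big)^{-r}.
\]
The total power of $s$ is positive, so the integral is bounded by a constant times the same expression at $s=t$. Some $P_f$ is non-zero, so \eqref{roth} gives $\rho_G^{-1}\leq C|K|^{1+\eps}$. Hence
\[
(\sqrt t/\rho_G)^4\leq C\,t^{-2\eps}(\sqrt t\,|K|)^{4+4\eps},
\]
and the factor $t^{-2\eps}$ is compensated by the term $4\eps$ in the exponent.
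\end{proof}

\subsection{Non-planarity}

When a line joins two different faces, the decreasing function depends on its momentum and almost freezes it.

\begin{lemma}\label{lem:handle}
In case (b), suppose that $\Gl$ is planar and let $H\in\cP(a)$. Then
\[
\cL_l(\Psi_{\Gl}H)\in\cB(a-2+\sigma).
\]
\end{lemma}

\begin{proof}
One face of $\Gl$ has momentum $k+P$, with $P$ independent of $k$. The bound \eqref{qint} therefore comes with the extra factor $(1+\|\theta(k+P)\|/\sqrt t)^{-5}$. We claim that, uniformly in $x\in\R^4$,
\begin{equation}\label{count}
\sum_{k\in\Z^4}e^{-tk^2/2}\big(1+\|\theta k+x\|/\sqrt t\big)^{-5}\leq Ct^{-2\eps}.
\end{equation}
Let $\Lambda\geq1$. By \eqref{roth}, the points $\theta k$ with $|k|\leq\Lambda$ are at mutual distance at least $c_\eps(2\Lambda)^{-1-\eps}$ in $\R^4/\Z^4$. So at most $C(1+\delta\Lambda^{1+\eps})^4$ of them satisfy $\|\theta k+x\|\leq\delta$.

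Take $\Lambda=2^it^{-1/2}$ and $\delta=2^j\sqrt t$ with $i,j\geq0$. The number of points is at most $C2^{8i+4j}t^{-2\eps}$. On the corresponding dyadic shell the summand is at most $C2^{-9i-5j}$. Summing over $i$ and $j$ proves \eqref{count}.

The total power of $t$ is $1+(|w|-a-\eta)/2-2\eps$, and $\eta+4\eps=\sigma$.
\end{proof}

\section{Power counting}\label{sec:power}

We begin with the flat amplitudes. The following lemma is the ordinary renormalization theorem, in the form we need.

\begin{lemma}\label{lem:flat}
For every connected planar graph $G$ with $I(G)\leq I_0$, the amplitude $R_G^{\flat,t}$ continues analytically to $\cD$ and belongs to $\cB(a(G))$.
\end{lemma}

\begin{proof}
We use induction on $I(G)$. The statement holds for a vertex, and it follows from \eqref{bridge} if $G$ has a bridge. Let $G$ be 1PI, and write $a=a(G)$ and $\omega=\omega(G)$. We have
\begin{equation}\label{book}
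a(\Gl)+2+\eta=a-4\eps .
\end{equation}
So \eqref{flow} and \eqref{loop} give $t\partial_tR^{\flat,t}_G\in\cB(a)$.

If $|w|>\omega$, then $|w|>a$ and $\partial^w\kappa_G=0$. Integrating the flow from $0$ to $t$ gives the continuation of $\partial^wR^{\flat,t}_G$ and the bound \eqref{B}.

If $|w|\leq\omega$, then $|w|<a$. At $K=0$ and $t=1$, the derivative $\partial^wR^{\flat,t}_G$ is holomorphic on $\cD$ by the choice of $\kappa_G$ and $\cD$. Integrating the flow from $1$ down to $t$ bounds it at $K=0$ by $Ct^{(|w|-a)/2}$. Taylor's formula, with remainder of order $\omega+1$, extends the continuation and the bound to all $K$.
\end{proof}

For a planar graph we put $\bar R_G^t=R_G^t/\Psi_G$. By lemma \ref{lem:phase}, the statements below do not depend on the marking.

\begin{lemma}[Power counting]\label{lem:power}
For every connected graph $G$ with $I(G)\leq I_0$, the amplitude $R_G^t$ continues analytically to $\cD$, and the following hold.
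\begin{itemize}
\item[(i)] If $g(G)=0$, then $\bar R_G^t\in\cP(a(G))$.
\item[(ii)] If $g(G)=0$, then at resonant momenta $\bar R^t_G-R_G^{\flat,t}$ satisfies the bounds of $\cB(-r)$ for every $r$.
\item[(iii)] If $g(G)\geq1$, then $R_G^t\in\cB(a(G)-4)$.
\end{itemize}
In particular $R_G^t\in\cB(a(G))$ in all cases.
\end{lemma}

\begin{proof}
Elementary shifts preserve resonance, so (i) can be proved separately at resonant and at non-resonant momenta. At resonant momenta it follows from (ii) and lemma \ref{lem:flat}. Indeed $\rho_G=0$ there, finite differences of $R^{\flat,t}_G$ are integrals of its derivatives, and the error term has an arbitrarily high power of $t$.

We use induction on $I(G)$ and write $a=a(G)$. For a single vertex, $\bar R_G^t$ equals the flat amplitude at resonant momenta and vanishes at all others. So (i) and (ii) hold.

\medskip\noindent\emph{Graphs with a bridge.}
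We use \eqref{bridge} and the inequality $a(G_1)+a(G_2)-2\leq a$. If $g(G)\geq1$, one of $G_1$, $G_2$ satisfies (iii), and so does $G$.

If $G$ is planar, suitable markings give $\bar R^t_G=\bar R^t_{G_1}C^t\bar R^t_{G_2}$. An elementary shift of $G$ acts on each $G_i$ either trivially or as an elementary shift. To see this for a shift between a leg in $X$ and a leg in $Y$, note that the momentum passes through the bridge, whose ends lie on the faces $XU_k$ and $U_{-k}Y$. We also have $\rho_G\leq\rho_{G_1}+\rho_{G_2}$. The Leibniz rule gives (i).

Suppose that $G$ is resonant. All faces of $G_1$ except $XU_k$ are faces of $G$, so they have zero momentum. By conservation $XU_k$ has zero momentum too. Thus $G_1$ is resonant, and likewise $G_2$. Statement (ii) for $G$ follows from (ii) for $G_1$ and $G_2$.

\medskip\noindent\emph{Planar 1PI graphs, non-resonant momenta.}
By \eqref{flow}, lemma \ref{lem:face} and \eqref{book}, we have $t\partial_t\bar R_G^t\in\cP(a-4\eps)$. The counterterm vertex vanishes at these momenta. So, for $\Re n\ll0$, the amplitude is the integral of the flow from $0$ to $t$. Lemma \ref{lem:divisor} continues this integral to $\cD$ and gives (i).

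\medskip\noindent\emph{Planar 1PI graphs, resonant momenta.}
Each $\Gl$ is then resonant for every value of $k$. By lemma \ref{lem:face},
\[
t\partial_t\big(\bar R_G^t-R_G^{\flat,t}\big)=\sum_l\cL_l\big(\bar R_{\Gl}^t-R_{\Gl}^{\flat,t}\big)+\sum_l(\cL_l-\cL_l^\flat)R_{\Gl}^{\flat,t}.
\]
The first sum satisfies the bounds of $\cB(-r)$ for every $r$, by induction and \eqref{loop}. For the second we use the Poisson formula, which gives
\[
\Big|\sum_{k\in\Z^4}h(k)-\int_{\R^4}h\,\Big|\leq C_j\max_{|v|=j}\|\partial_k^vh\|_{L^1}\qquad\text{for every }j\geq5.
\]
By lemma \ref{lem:flat}, each derivative in $k$ gains $\sqrt t$. So the second sum also satisfies the bounds of $\cB(-r)$ for every $r$.

For $\Re n\ll0$, both $\bar R_G^t$ and $R_G^{\flat,t}$ tend to $\kappa_G$ as $t\to0$. Integrating from $0$ to $t$ gives the continuation to $\cD$ and (ii).

\medskip\noindent\emph{Non-planar 1PI graphs.}
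If $\Gl$ is non-planar, then (iii), \eqref{loop} and \eqref{book} give $\cL_lR^t_{\Gl}\in\cB(a-4)$. If $\Gl$ is planar, we are in case (b). Lemma \ref{lem:handle} then gives the same conclusion, because $a(\Gl)-2+\sigma=a-4$.

Hence $t\partial_tR_G^t\in\cB(a-4)$. There is no counterterm and $a-4<0$, so we can integrate from $0$ to $t$. This proves (iii).
\end{proof}

\begin{rem}
The proof uses \eqref{roth} only for the value of $\eps$ fixed in \eqref{params}. So if \eqref{roth} holds for a single $\eps$, all graphs with fewer than $1/(8\eps)$ lines are still finite. If it fails for some $\eps$, under the hypothesis of proposition \ref{prop:sharp}, the divergent six-point graph of appendix \ref{app:sharp} has $O(1/\eps)$ lines.
\end{rem}

\section{Renormalization}\label{sec:ren}

\subsection{Finiteness of the amplitudes}

\begin{lemma}\label{lem:finite}
For every 1PI graph $G$ with $I(G)\leq I_0$, the amplitude $R_G$ continues analytically to $\cD$ and is polynomially bounded in the external momenta.
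\end{lemma}

\begin{proof}
Choose which lines carry $C^{\rm soft}$, and cut them. The remaining connected components $G_i$ each have at least one leg, and they contribute the factors $R^1_{G_i}$. By lemma \ref{lem:power} these factors are holomorphic on $\cD$ and polynomially bounded, together with all their $q$ derivatives.

The loop momenta which remain can be chosen among the momenta of the soft lines. On these lines $k^2+m^2$ is bounded away from zero. So $C^{\rm soft}$ is smooth in $q$ and decreases rapidly in $(k,q)$, with all its $q$ derivatives. The remaining sums and integrals therefore converge, are holomorphic on $\cD$, and are polynomially bounded.
\end{proof}

Only finitely many graphs contribute to a given function at a given order. The number $I_0$ is arbitrary, and the counterterms do not depend on it. So all orders are finite, and it remains to determine the form of the counterterms.

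\subsection{The scalar model}

Every graph has an even number of legs, so only graphs with two or four legs have counterterms. For four legs $\kappa_\gamma$ is a constant, and for two legs it is a combination of $1$ and $K^2$. The factor $\prod_f\tau(W_f)$ distributes the legs among traces. The possible results are exactly the monomials \eqref{monomials}. With lemma \ref{lem:finite}, this proves theorem \ref{thm:phi}.\qed

\subsection{Yang--Mills theory}

\subsubsection{Constant modes and reversal}

Let $S^{\rm ct}_h$ be the contribution to the action of all counterterm vertices \eqref{ctvertex} with $h$ loops. The term $(J,\partial c)$ of $S_{\rm cl}$ does not occur in 1PI graphs with loops. All vertices which do occur are cubic or quartic and are built from the bracket. They have two properties.
\begin{itemize}
\item Fix the cyclic order of all legs but one, and insert the last leg in each possible position. The resulting polynomials add up to zero.
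\item Reversing the cyclic order changes the sign of the polynomial of a cubic vertex and preserves that of a quartic vertex.
\end{itemize}
For cubic vertices both follow from antisymmetry. For the quartic vertex they are read off from its polynomial, which for the order $(1234)$ and polarizations $\xi_j$ is proportional to
\[
2(\xi_1\cdot\xi_3)(\xi_2\cdot\xi_4)-(\xi_1\cdot\xi_2)(\xi_3\cdot\xi_4)-(\xi_1\cdot\xi_4)(\xi_2\cdot\xi_3).
\]

\begin{lemma}\label{lem:zero}
The vertices of $S^{\rm ct}_h$ vanish when one of their legs has zero lattice momentum. On traceless fields, its cubic terms involve the algebra only through $(X,Y\times Z)$.
\end{lemma}

\begin{proof}
Group together the graphs $\gamma$ which differ only by the position of the leg $j$ around its vertex. They have the same genus and the same underlying ordinary graph. If $p_j=0$, they also have the same factor $\prod_f\tau(W_f)$. Since $\kappa_\gamma$ is linear in the polynomial of that vertex, the first property above shows that their sum vanishes.

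On traceless fields, a counterterm with three legs is non-zero only if the legs lie on one face. Reverse all cyclic orders in $\gamma$. This preserves the genus and reverses the word of that face. A graph with three legs has an odd number of cubic vertices, so $\kappa_\gamma$ changes sign. Hence only $\tau(XYZ)-\tau(XZY)$ occurs.
\end{proof}

The cubic and quartic vertices of $S_{\rm cl}$ also vanish when a leg has zero lattice momentum. So the zero modes kept in $C^1$ cancel in the sum over graphs. The sum $\Gamma^R$ of $S_{\rm cl}$ and all the renormalized 1PI amplitudes is therefore the 1PI functional of $S_{\rm cl}+\sum_hS_h^{\rm ct}$ on traceless fields. By lemma \ref{lem:finite} it is holomorphic at $n=0$ at each order.

\subsubsection{The regularized identities}

The next lemma is the regularized action principle of \cite{tHV,BM}. We check that its proof applies to the torus.

\begin{lemma}\label{lem:ST}
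Let each $z_i$ be a formal series in $\lambda^2$ with constant term $1$. At each order and for $\Re n\ll0$, the 1PI functional $\Gamma_z$ of $S_z$ satisfies \eqref{ST}.
\end{lemma}

\begin{proof}
The first identity holds graph by graph, since the vertices contain $J$ and $\bar c$ only through $J+\partial\bar c$. For the second, consider the variation
\[
\delta A=\frac{\delta S_z}{\delta J},\qquad \delta c=\frac{\delta S_z}{\delta L},\qquad\delta\bar c=\partial\cdot A .
\]
It preserves traceless fields, and it leaves $S_z$ invariant because $S_z$ satisfies \eqref{ST}. We need the Schwinger--Dyson equation for the insertion $(\delta\Phi,\delta S_z/\delta\Phi)$, where $\Phi$ is $A$, $c$ or $\bar c$.

Fix the lattice momenta of all lines of a graph. What remains is an $n$-dimensional Feynman integral whose lines have positive masses $|k|$. In such an integral one may shift momenta and cancel a numerator $K_l^2$ against the propagator of $l$. The free part of $\delta S_z/\delta\Phi$ cancels in this way one line leaving the insertion. There are three possibilities for the other end of that line.
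\begin{itemize}
\item It lies on an interaction vertex. The result cancels the insertion of the interaction part of $\delta S_z/\delta\Phi$.
\item It lies on the source of $\Phi$. This gives the source term of the equation.
\item It lies on $\delta\Phi$ itself. We get the integral $\int d^nq$ of a polynomial, which is zero.
\end{itemize}
For $\Re n\ll0$ all the lattice sums converge absolutely (appendix \ref{app:dim}), so these identities can be summed over the lattice momenta. We add them for $A$, $c$ and $\bar c$, use the invariance of $S_z$, and take the Legendre transform. This gives
\[
\Big(\frac{\delta\Gamma_z}{\delta J},\frac{\delta\Gamma_z}{\delta A}\Big)+\Big(\frac{\delta\Gamma_z}{\delta L},\frac{\delta\Gamma_z}{\delta c}\Big)+\Big(\partial\cdot A,\frac{\delta\Gamma_z}{\delta\bar c}\Big)=0.
\]
In view of the first identity, this is $\cS(\hat\Gamma_z)=0$.
\end{proof}

\subsubsection{The form of the counterterms}

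We now construct $z$ such that $S_z=S_{\rm cl}+\sum_hS^{\rm ct}_h$ on traceless fields. This will give $\Gamma_z=\Gamma^R$. Theorem \ref{thm:YM} then follows from lemma \ref{lem:finite} and from lemma \ref{lem:ST}, continued analytically to $n=0$.

A subscript $h$ denotes the term of loop order $h$, where $z_i^{(h)}$ counts as order $h$. Suppose that the $z_i^{(j)}$ with $j<h$ have been found, so that the equality holds below order $h$. Set the higher coefficients to zero for the moment, and put
\[
\Delta=S_h^{\rm ct}-(S_z)_h .
\]
The coefficients of $\Delta$ are polynomials in $1/n$ without constant term. Below order $h$ we have $\Gamma_z=\Gamma^R$, while $(\Gamma_z)_h=\Gamma^R_h-\Delta$. Hence $\Gamma_z$ continues meromorphically to $\cD$ through order $h$, and $-\Delta$ is the pole part of $(\Gamma_z)_h$ at $n=0$.

Lemma \ref{lem:ST} has two consequences. First, $\Delta$ depends on $J$ and $\bar c$ only through $J+\partial\bar c$, so we may set $\bar c=0$. Second, restrict $\cS(\hat\Gamma_z)=0$ to four-dimensional external momenta and polarizations, and take the pole part at order $h$. All lower orders are holomorphic at $n=0$. We obtain
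\begin{equation}\label{linear}
\cS'\Delta=0,
\end{equation}
where $\cS'$ is the linearization of $\cS$ at $\hat S_{(1,1,1)}$.

The functional $\Delta$ has dimension at most four and is invariant under the orthogonal group. It has ghost number zero, where $c$, $J$, $L$ have ghost numbers $1$, $-1$, $-2$. Since the fields are traceless, each of its traces contains at least two fields. With lemma \ref{lem:zero}, this leaves
\begin{align}
\Delta={}&a_0(A_\mu,A_\mu)+a_1(\partial_\mu A_\nu,\partial_\mu A_\nu)+a_2(\partial\cdot A,\partial\cdot A)+a_3(\partial_\mu A_\nu,A_\mu\times A_\nu)+\Delta_4(A)\notag\\
&+b_1(J_\mu,\partial_\mu c)+b_2(J_\mu,A_\mu\times c)+b_3(L,c\times c).\label{Delta}
\end{align}
Here $\Delta_4$ is a combination of
\[
\tau(A_\mu A_\mu A_\nu A_\nu),\quad\tau(A_\mu A_\nu A_\mu A_\nu),\quad\tau(A_\mu A_\mu)\,\tau(A_\nu A_\nu),\quad\tau(A_\mu A_\nu)\,\tau(A_\mu A_\nu).
\]
The last two come from planar graphs with two broken faces.

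Changing $z_i^{(h)}$ subtracts from $\Delta$ a multiple of $\partial S_z/\partial z_i$ at $z=(1,1,1)$. These three functionals have the form \eqref{Delta} and solve \eqref{linear}. We choose $z_2^{(h)}$ and $z_3^{(h)}$ so that $b_1=b_2=0$, and then $z_1^{(h)}$ so that $a_1=0$. These choices are polynomials in $1/n$ without constant term, and they do not depend on $\theta$. It remains to show that now $\Delta=0$.

Since $\theta$ is of Roth type, some entry $\theta_{\mu\nu}$ is not an integer. The basis vectors $p_1=e_\mu$ and $p_2=e_\nu$ then satisfy $U_{p_1}\times U_{p_2}\neq0$. The term of \eqref{linear} of type $Jcc$ is $\pm b_3(J,\partial(c\times c))$. Evaluating it on these modes gives $b_3=0$.

Thus $\Delta$ depends only on $A$, and \eqref{linear} says that it is gauge invariant. In particular its part of lowest degree in $A$ is invariant under $\delta A_\mu=\partial_\mu c$. We apply this to each degree in turn.
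\begin{itemize}
\item The quadratic part gives $a_0p^2+a_2(p^2)^2=0$ for all $p\in\Z^4\setminus\{0\}$. So $a_0=a_2=0$.
\item The variation of the cubic part has a kernel proportional to
\[
a_3\sin(\pi p_1\cdot\theta p_2)\big[(p_1^2\,\mathbf 1-p_1\otimes p_1)-(p_2^2\,\mathbf 1-p_2\otimes p_2)\big].
\]
The modes chosen above give $a_3=0$.
\item The kernel of $\Delta_4$ has the form
\[
\beta_1(\xi_1\cdot\xi_2)(\xi_3\cdot\xi_4)+\beta_2(\xi_1\cdot\xi_3)(\xi_2\cdot\xi_4)+\beta_3(\xi_2\cdot\xi_3)(\xi_1\cdot\xi_4),
\]
where the $\beta_i$ depend only on the four non-zero lattice momenta. It must vanish for $\xi_4=p_4$ and all $\xi_1,\xi_2,\xi_3\in\R^4$. The three trilinear forms so obtained are linearly independent, so $\beta_1=\beta_2=\beta_3=0$.
\end{itemize}
The coefficients $a_i$, $b_i$, $\beta_i$ do not depend on the additional momenta. So $\Delta=0$ on $d$-dimensional fields as well. This completes the induction and the proof of theorem \ref{thm:YM}.\qed

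\begin{rem}
The double-trace terms in $\Delta_4$ are present graph by graph. Their cancellation at one loop was found by direct computation in \cite{KW}. The argument above gives it at all orders.
\end{rem}

\section{Conclusion}

For $\theta$ of Roth type, Yang--Mills theory on the non-commutative four-torus is renormalizable to all orders, with its classical action and its BRS symmetry unchanged. The only graphs which need a subtraction are planar, and they need it only when each face carries zero total momentum. Their counterterms are those of flat space. The same analysis renormalizes the $\phi^4$ model once all the products of traces in \eqref{monomials} are admitted.

The results are perturbative, and they do not address the stability of the trivial vacuum discussed in \cite{GHLL}. The bounds depend on the constants $c_\eps$ in \eqref{roth}. They are not uniform in $\theta$ and give no control of the limit to Moyal space. Finally, proposition \ref{prop:sharp} concerns individual graphs. We have not excluded cancellations between different graphs when $\theta$ is not of Roth type.

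\appendix

\section{Dimensional regularization}\label{app:dim}

We use the standard construction \cite[Ch.~4]{Col}, \cite{Eti}. The additional components of momenta and polarizations belong to the Euclidean space $E$ of finite real sequences. All functions of such vectors are invariant under the isometries of $E$ and smooth on finite-dimensional subspaces.

Let $F$ be a Schwartz function of $q$ depending on other vectors. Choose a subspace $V$ of finite dimension $r$ containing these vectors, and a unit vector $y\perp V$. Then
\begin{equation}\label{dimint}
\int d^nq\,F(q)=\frac{\pi^{(n-r)/2}}{\Gamma(\frac{n-r}2)}\int_Vdv\int_\R ds\,|s|^{n-r-1}F(v+sy).
\end{equation}
The expression $|s|^{n-r-1}/\Gamma(\frac{n-r}{2})$ is an entire function of $n$ with values in the tempered distributions. So \eqref{dimint} is bounded by finitely many Schwartz seminorms of $F$ on $V\oplus\R y$, locally uniformly in $n$. It commutes with derivatives along $V$.

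Two polarizations in a bilinear form $B$ are contracted by summing $B(e,e)$ over an orthonormal basis of $\R^4\oplus V$ and adding $(n-r)B(y,y)$. Here $V$ also contains the loop momentum.

Both operations are independent of $V$ and $y$. The integral is translation invariant, homogeneous of degree $n$, and obeys the usual rules for Gaussian integrals, such as $\int d^nq\,e^{-\alpha q^2}=(\pi/\alpha)^{n/2}$. The combination $\int d^4k\int d^nq$ is the same construction on $\R^4\oplus E$, with $4+n$ in place of $n$. This gives the invariance of the flat amplitudes under the full orthogonal group.

\paragraph{Convergence for $\Re n\ll0$}
Fix the Schwinger parameters $\alpha_l$ of a graph. Let $M(\alpha)$ be the matrix of $\sum_l\alpha_lK_l^2$ in the loop momenta, and let $\cU=\det M$. The $q$ integrals give $\cU^{-n/2}$, times a polynomial in $n$, $\alpha$, $\cU^{-1}$ and the momenta, times a Gaussian in the external $q_j$. The coefficients of this Gaussian are $O(\sum_l\alpha_l)$.

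For $\alpha_l\leq1$, the smallest eigenvalue of $M$ is at least a constant times $\cU$. So the lattice sums of absolute values are bounded by a fixed power of $\cU^{-1}$, times a polynomial in the external momenta. The whole integrand, and each of its $q$ derivatives, is thus $O(\cU^{-\Re n/2-C})$ with $C$ depending only on the graph. It is bounded for $\Re n\ll0$. Parameters $\alpha_l>1$ only add polynomial factors, which are controlled by $e^{-\alpha_l(k^2+m^2)}$.

This gives absolute convergence. It also justifies \eqref{flow} and the stated limits as $t\to0$. The rule that polynomials integrate to zero is the vanishing of a boundary term at $\alpha_l=0$.

\paragraph{Meromorphy}
Apart from counterterm coefficients, a Taylor coefficient at $K=0$ of a flat amplitude with $t=1$ is a finite sum of integrals
\[
\int_{[0,1]^I}d\alpha\;\cU^{-n/2-j}\,\Pi(\alpha,n)\,e^{-m^2\sum_l\alpha_l},
\]
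with $j$ an integer and $\Pi$ a polynomial. Order the $\alpha_l$ and take their successive ratios as variables, as in \cite{Hepp}. In each such sector $\cU$ is a monomial times a polynomial bounded below by $1$. Taylor expansion in the sector variables shows that the integral is meromorphic on $\mathbb C$. Its poles are rational numbers with bounded denominators.

\section{Matrices of Roth type}\label{app:roth}

We show that almost every skew-symmetric $\theta$ is of Roth type. The condition depends only on the entries modulo $1$, so we take the six independent entries uniform in $[0,1]$. Fix $\eps>0$. For $p\neq0$ let $Q=\max_\mu|p_\mu|$ and $\delta=Q^{-1-\eps}$. We may assume that $|p_1|=Q$ and that $4Q\delta<1$.

Suppose that $\|\theta p\|\leq\delta$, and write $\theta p=j+x$ with $j\in\Z^4$ and $|x_\mu|\leq\delta$. Since $p\cdot\theta p=0$, we have $|p\cdot j|=|p\cdot x|<1$. Hence $p\cdot j=0$, and
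\[
p_2j_2+p_3j_3+p_4j_4\equiv0\pmod Q.
\]
This congruence has $Q^2\gcd(p)$ solutions $(j_2,j_3,j_4)$ modulo $Q$.

Condition on $\theta_{23},\theta_{24},\theta_{34}$. The components $(\theta p)_\mu$, $\mu=2,3,4$, are then independent and uniform in $\R/Q\Z$. So the probability that $\|\theta p\|\leq\delta$ is at most
\[
Q^2\gcd(p)\,(2\delta/Q)^3=8\gcd(p)\,Q^{-4-3\eps}.
\]
Writing $p$ as a multiple of a primitive vector shows that this is summable over $p$.

By the Borel--Cantelli lemma, for almost every $\theta$ only finitely many $p$ satisfy $\|\theta p\|\leq\delta$. None of them has $\|\theta p\|=0$, for otherwise all its multiples would satisfy the inequality too. So \eqref{roth} holds for this $\eps$. It remains to let $\eps$ run through a sequence tending to zero.

\section{A divergent graph}\label{app:sharp}

We prove proposition \ref{prop:sharp}. By hypothesis there are $\eps>0$ and infinitely many $k\in\Z^4$ with $0<\|\theta k\|\leq|k|^{-1-\eps}$.

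Let $N=2s$, and take a cycle with $r+s$ vertices $\tau(\phi^4)$. At $s$ of these vertices, the two free legs are external and carry zero momentum. At each of the other $r$, the two free legs alternate with the lines of the cycle and are joined to each other. The only 1PI subgraphs with $\omega\geq0$ are these $r$ tadpoles, since any subgraph containing the cycle has at least six legs.

Let $k$ be the momentum of the cycle. The counterterm of a tadpole is supported at $k=0$, and it makes that term finite. For $k\neq0$ and $d=4$, Poisson summation gives the value of the tadpole:
\[
T(k)=\int_0^\infty d\alpha\;e^{-\alpha m^2}\frac{\pi^2}{\alpha^2}\sum_{j\in\Z^4}e^{-\pi^2|\theta k-j|^2/\alpha}\;\geq\; c_0\|\theta k\|^{-2},
\]
with $c_0>0$ depending only on $m$. The lower bound comes from the nearest lattice point $j$ and the range $\|\theta k\|^2\leq\alpha\leq2\|\theta k\|^2$.

Apart from the term $k=0$, the amplitude is the series of positive terms
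\[
\sum_{k\neq0}\frac{T(k)^r}{(k^2+m^2)^{r+s}}.
\]
Infinitely many of these terms are at least a constant times $|k|^{2\eps r-2s}$. The series therefore diverges as soon as $r\geq s/\eps$.\qed

\begin{thebibliography}{99}

\bibitem{Bla} D.~N.~Blaschke, E.~Kronberger, A.~Rofner, M.~Schweda, R.~I.~P.~Sedmik and M.~Wohlgenannt, \emph{On the problem of renormalizability in non-commutative gauge field models: a critical review}, arXiv:0908.0467.

\bibitem{BM} P.~Breitenlohner and D.~Maison, \emph{Dimensional renormalization and the action principle}, Commun. Math. Phys. \textbf{52} (1977) 11.

\bibitem{CR} I.~Chepelev and R.~Roiban, \emph{Convergence theorem for non-commutative Feynman graphs and renormalization}, JHEP \textbf{03} (2001) 001.

\bibitem{Col} J.~C.~Collins, \emph{Renormalization}, Cambridge University Press, 1984.

\bibitem{CDS} A.~Connes, M.~R.~Douglas and A.~Schwarz, \emph{Noncommutative geometry and matrix theory: compactification on tori}, JHEP \textbf{02} (1998) 003.

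\bibitem{CoRi} A.~Connes and M.~A.~Rieffel, \emph{Yang--Mills for non-commutative two-tori}, Contemp. Math. \textbf{62} (1987) 237.

\bibitem{DPV} D.~D'Ascanio, P.~Pisani and D.~V.~Vassilevich, \emph{Renormalization on noncommutative torus}, Eur. Phys. J. C \textbf{76} (2016) 180, arXiv:1602.01479.

\bibitem{Eti} P.~Etingof, \emph{Note on dimensional regularization}, in Quantum Fields and Strings: A Course for Mathematicians, vol.~1, AMS, 1999.

\bibitem{Filk} T.~Filk, \emph{Divergencies in a field theory on quantum space}, Phys. Lett. B \textbf{376} (1996) 53.

\bibitem{GIV} V.~Gayral, B.~Iochum and D.~V.~Vassilevich, \emph{Heat kernel and number theory on NC-torus}, Commun. Math. Phys. \textbf{273} (2007) 415, hep-th/0607078.

\bibitem{GAO} A.~Gonz\'alez-Arroyo and M.~Okawa, \emph{Twisted Eguchi--Kawai model: a reduced model for large-$N$ lattice gauge theory}, Phys. Rev. D \textbf{27} (1983) 2397.

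\bibitem{GW} H.~Grosse and R.~Wulkenhaar, \emph{Renormalisation of $\phi^4$-theory on noncommutative $\R^4$ in the matrix base}, Commun. Math. Phys. \textbf{256} (2005) 305.

\bibitem{GHLL} Z.~Guralnik, R.~C.~Helling, K.~Landsteiner and E.~Lopez, \emph{Perturbative instabilities on the non-commutative torus, Morita duality and twisted boundary conditions}, hep-th/0204037.

\bibitem{GMRT} R.~Gurau, J.~Magnen, V.~Rivasseau and A.~Tanasa, \emph{A translation-invariant renormalizable non-commutative scalar model}, Commun. Math. Phys. \textbf{287} (2009) 275.

\bibitem{Hepp} K.~Hepp, \emph{Proof of the Bogoliubov--Parasiuk theorem on renormalization}, Commun. Math. Phys. \textbf{2} (1966) 301.

\bibitem{tHV} G.~'t~Hooft and M.~Veltman, \emph{Regularization and renormalization of gauge fields}, Nucl. Phys. B \textbf{44} (1972) 189.

\bibitem{KKS} G.~Keller, C.~Kopper and M.~Salmhofer, \emph{Perturbative renormalization and effective Lagrangians in $\Phi^4_4$}, Helv. Phys. Acta \textbf{65} (1992) 32.

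\bibitem{KW} T.~Krajewski and R.~Wulkenhaar, \emph{Perturbative quantum gauge fields on the noncommutative torus}, Int. J. Mod. Phys. A \textbf{15} (2000) 1011, hep-th/9903187.

\bibitem{MRS} S.~Minwalla, M.~Van Raamsdonk and N.~Seiberg, \emph{Noncommutative perturbative dynamics}, JHEP \textbf{02} (2000) 020.

\bibitem{Pol} J.~Polchinski, \emph{Renormalization and effective Lagrangians}, Nucl. Phys. B \textbf{231} (1984) 269.

\bibitem{Roth} K.~F.~Roth, \emph{Rational approximations to algebraic numbers}, Mathematika \textbf{2} (1955) 1.

\bibitem{VT} F.~Vignes-Tourneret, \emph{Renormalization of the orientable non-commutative Gross--Neveu model}, Ann. Henri Poincar\'e \textbf{8} (2007) 427, math-ph/0606069.

\bibitem{Wal} J.-C.~Wallet, \emph{Noncommutative gauge theories: Yang--Mills extensions and beyond. An overview}, arXiv:2510.19112.

\bibitem{ZJ} J.~Zinn-Justin, \emph{Renormalization of gauge theories}, in Trends in Elementary Particle Theory, Lecture Notes in Physics \textbf{37}, Springer, 1975.

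\end{thebibliography}

\end{document}
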